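# The Tracy–Widom law for sparse and Wigner matrices beyond the rate $N^{-1/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a real symmetric sparse random matrix with sparsity parameter $N^\delta\le q\le N^{1/2}$. We centre and scale its largest eigenvalue by explicit functions of finitely many traces $\operatorname{Tr}H^n$. The resulting statistic converges to the Tracy–Widom law at rate $N^{-2/3}+N^{-1/3+o(1)}q^{-1}$. For Wigner matrices we obtain the rate $O(N^{-2/3})$ with a deterministic centring.

## 1. Results

**Assumption 1.** $H=(h_{ab})$ is a real symmetric $N\times N$ matrix whose entries with $a\le b$ are independent and centred. The off-diagonal entries are identically distributed with variance $1/N$. The diagonal entries are identically distributed. For some fixed $\delta>0$ and some $N^\delta\le q\le N^{1/2}$,
$$\mathbb E|h_{ab}|^l\le C_l\,N^{-1}q^{2-l}\qquad(l\ge2).$$

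This includes centred, normalized Erdős–Rényi adjacency matrices ($q^2=Np$, $p\le1/2$) and Wigner matrices ($q=\sqrt N$). We write $\lambda_1$ for the largest eigenvalue and $\operatorname{tr}=N^{-1}\operatorname{Tr}$. Let $c_l$ be $N$ times the $l$th cumulant of $h_{12}$, so that $c_l=O(q^{2-l})$.

### Previous results

For i.i.d. entries with $c_4\ge cq^{-2}$ and $q\ge N^{1/6+\delta}$, Bucht, Schnelli and Xu [BSX] proved that
$$\sup_{r\ge r_0}\Big|\mathbb P\big(N^{2/3}(\lambda_1-2-c_4-\chi)\le r\big)-\mathrm{TW}_1(r)\Big|\le N^\omega\big(N^{-1/3}+N^{2/3}q^{-4}\big),\tag{1.1}$$
where $\chi=\operatorname{tr}H^2-1$. They conjectured that a refined edge gives the rate $N^{-1/3+\omega}$ for all $q\ge N^\delta$. In that full range, Huang and Yau [HY] proved convergence around a random edge $\widetilde L$, with an unspecified rate $N^{-c}$, building on [LS, HLY, HK, L].

For Wigner matrices, Bourgade [B] obtained the rate $N^{-2/9+\omega}$, and Schnelli and Xu [SX] improved it to $N^{-1/3+\omega}$. For the GOE of even size, Johnstone and Ma [JM] obtained $O(N^{-2/3})$. To my knowledge these are the best rates available.

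### The statistic

Fix an odd integer $K\ge2+3/\delta$. For $\kappa\in\mathbb R^K$ put
$$\zeta(w)=\frac1w+\sum_{j=1}^K\kappa_jw^{j-1},\qquad m_n(\kappa)=\frac1{n+1}[w^{-1}]\,\zeta(w)^{n+1}.\tag{1.2}$$
This is the formula for moments in terms of free cumulants. By Lagrange inversion, it says that $g(z)=\sum_{n\ge0}m_nz^{-n-1}$ solves $\zeta(g(z))=z$.

The relation is triangular. Thus for a symmetric matrix $Y$ there is a unique $\kappa(Y)$ with $m_n(\kappa(Y))=\operatorname{tr}Y^n$ for $n\le K$, and it is a polynomial in these traces. The semicircle law corresponds to $\kappa^0=(0,1,0,\dots,0)$.

For $\kappa$ near $\kappa^0$, let $w_*$ be the critical point of $\zeta$ near $1$, and set
$$L(\kappa)=\zeta(w_*),\qquad \beta(\kappa)=\big(\zeta''(w_*)/2\big)^{1/3}.$$
Extend $L$ and $\beta$ smoothly to $\mathbb R^K$, with bounded derivatives and $|L-2|,|\beta-1|\le1/4$. The extension matters only on an event of negligible probability. With $\kappa=\kappa(H)$, define
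$$\widehat\lambda=N^{2/3}\Big(\frac{\lambda_1-L(\kappa)}{\beta(\kappa)}+\frac K{2N}\Big).$$
No parameter of the entry distribution enters this formula.

**Theorem 1.** Under Assumption 1, for every $r_0\in\mathbb R$ and $\omega>0$,
$$\sup_{r\ge r_0}\big|\mathbb P(\widehat\lambda\le r)-\mathrm{TW}_1(r)\big|\le C\Big(N^{-2/3}+\frac{N^{-1/3+\omega}}q\Big).$$
The constant depends only on $r_0,\omega,\delta,K$ and $(C_l)$.

This bound is polynomially smaller than that in (1.1) throughout the range of (1.1), and it holds for all $q\ge N^\delta$. It equals the GOE rate once $q\ge N^{1/3+\omega}$. I do not claim that its second term is optimal.

**Theorem 2.** Suppose Assumption 1 holds with $q=\sqrt N$. Put $\gamma_2=N\mathbb Eh_{11}^2$ and $\gamma_4=N^2\mathbb Eh_{12}^4-3$. Then
$$\sup_{r\ge r_0}\Big|\mathbb P\Big(N^{2/3}\Big(\lambda_1-2-\frac{\gamma_4+\gamma_2-5/2}N\Big)\le r\Big)-\mathrm{TW}_1(r)\Big|\le CN^{-2/3}.$$

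**Corollary 3.** Suppose, in addition to Assumption 1, that the entries with $a\le b$ are i.i.d. and $c_4\ge cq^{-2}$. Let $\widetilde L$ be the random edge of [L, HY], and take $K$ large enough. Then
$$\sup_{r\ge r_0}\Big|\mathbb P\Big(N^{2/3}\frac{\lambda_1-\widetilde L}{\beta(\kappa(H))}\le r\Big)-\mathrm{TW}_1(r)\Big|\le CN^{-1/3+\omega}.$$
If $q\ge N^{1/6}$, the factor $\beta$ may be omitted.

This proves the conjecture of [BSX], with the natural scale factor included when $q<N^{1/6}$. The centring in (1.1) is the beginning of the expansion of $\widetilde L$, whose next deterministic term has order $q^{-4}$ [HY, Remark 2.5].

### Method

We smooth the indicator of $\{\lambda_1\le E\}$ by a very small GOE matrix (Section 3). We then interpolate between $H$ and the GOE by cumulant expansion, as in [LS, SX, BSX]. Two exact symmetries replace the computer-assisted cancellations of [BSX], to all orders (Section 4). They are orthogonal invariance and the invariance of $\{X-E\le0\}$ under congruence.

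Several ingredients have precedents. The smoothing recursion follows the pattern of Berry–Esseen proofs such as [G]. Lemma 7 is a counterpart of the unmatched-index expansions of [EYY, SX]. The Toeplitz model for free cumulants is Voiculescu's [V]. Extracting free cumulants with invariant differential operators is in the spirit of [BG].

## 2. Conventions and inputs

We write $O(N^{-\infty})$ for a quantity that is $O(N^{-D})$ for every $D$. An event holds *w.o.p.* if its complement has probability $O(N^{-\infty})$. We write $X\prec a$ if $|X|\le N^\nu a$ w.o.p. for every $\nu>0$.

Fix a small $\epsilon\le\delta/100$. Multiplicative constants may depend on $\epsilon$, but the constant in an exponent $N^{C\epsilon}$ never does. We write $O_*(a)$ for $O(N^{C\epsilon}a)$. Throughout, $N$ is large.

Let $W$ be an independent GOE matrix with $\mathbb EW_{ab}^2=(1+\delta_{ab})/N$. Let $\partial_{ab}$ be the derivative in the variable $Y_{ab}=Y_{ba}$, and let $\partial^\alpha$ denote a product of $|\alpha|$ such derivatives. Then $D_{ab}=(1+\delta_{ab})\partial_{ab}$ is the derivative in the direction $e_ae_b^T+e_be_a^T$.

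**Local law.** If $Y$ satisfies Assumption 1, then $\|Y\|\le3$ w.o.p., and
$$\max_{a,b}\big|(Y-z)^{-1}_{ab}-\delta_{ab}m_{sc}(z)\big|\prec q^{-1}+(N\operatorname{Im}z)^{-1/2}$$
for $|\operatorname{Re}z|\le5$ and $N^{-1+\epsilon}\le\operatorname{Im}z\le3$. Here $m_{sc}$ is the Stieltjes transform of the semicircle law. See [EKYY1, Theorem 2.8 and Lemma 4.3], and see [HK, Section 2] and [HKM] for general diagonal variance.

Let $\Omega$ be the set of symmetric matrices, with eigenpairs $(\lambda_i,u_i)$, such that
$$\|Y\|\le4,\qquad|\kappa(Y)-\kappa^0|\le N^{-\delta/4},\qquad\sum_{\lambda_i\in I}u_i(a)^2\le6|I|$$
for all $a$ and all intervals $I$ of length at least $N^{-1+\epsilon}$. By the local law and contour integration, $Y\in\Omega$ w.o.p. By the resolvent identity, w.o.p. $Y$ also stays in $\Omega$ when any one variable $Y_{ab}$ is changed by at most $2q^{-1/2}$.

**Cumulant expansion.** Let $f$ have derivatives bounded polynomially in $N$ and $\|Y\|$. By [HK, Lemma 2.1] with cutoff $q^{-1/2}$,
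$$\mathbb E[Y_{ab}f]=\sum_{l=2}^\ell\frac{\operatorname{cum}_l(Y_{ab})}{(l-1)!}\mathbb E\,\partial_{ab}^{l-1}f+O\Big(\frac{\sup_\Omega|\partial_{ab}^\ell f|}{Nq^{\ell-1}}\Big)+O(N^{-\infty}).\tag{2.1}$$

**Rigidity for Wigner matrices.** If $q=\sqrt N$, the $k$th eigenvalue is within $O_\prec(N^{-2/3}\min(k,N+1-k)^{-1/3})$ of its semicircle quantile. This follows from [EYY] and [EKYY2, Theorem 7.6] after rescaling by $1+O(1/N)$. In that case, therefore,
$$\operatorname{tr}Y^n-m_n(\kappa^0)\prec N^{-1},\qquad\#\{i:\lambda_i\ge\lambda_1-N^{-2/3}\}\prec1.\tag{2.2}$$

**The Gaussian rate.** The function $\mathrm{TW}_1$ is smooth. Its derivatives are bounded on right half-lines and decay exponentially at $+\infty$. Put
$$\Theta(x)=\mathrm{TW}_1\Big(N^{2/3}\Big(x+\frac1{2N}\Big)\Big),\qquad I_j=[-jN^{-2/3},\,jN^{-3/5}],\qquad\|f\|_j=\sup_{I_j}|f|.$$
Constants may depend on the fixed integer $j\ge1$. By monotonicity and the right tail of $\mathrm{TW}_1$, it suffices to compare distribution functions with $\Theta$ on each $I_j$.

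**Lemma 4.** $\|\mathbb P(\lambda_1(W)\le2+\cdot\,)-\Theta\|_j\le CN^{-2/3}$.

For even $N$ this is [JM, Theorem 2]. Odd $N$ is treated in the Appendix.

**Two elementary tools.** Let $f$ be smooth on a cube of side $h$ and fixed dimension, centred at $0$. Taylor's theorem and equivalence of norms on polynomials give, for $|\alpha|<m$,
$$h^{|\alpha|}|\partial^\alpha f(0)|\le C\Big(\sup|f|+h^m\max_{|\alpha'|=m}\sup|\partial^{\alpha'}f|\Big).\tag{2.3}$$
Next, let $0\le\Delta_j\le1$ be nondecreasing in $j$, and let $a\ge1/N$. Iterating $\lceil1/\epsilon\rceil$ times shows that
$$\Delta_j\le C_j(a+N^{-\epsilon}\Delta_{j+2})\text{ for all }j\quad\Longrightarrow\quad\Delta_j\le C_j'a\text{ for all }j.\tag{2.4}$$

**Thresholds.** A *threshold* is a function $\mathcal E_x=\mathcal E_0(\kappa)+x\,b(\kappa)$, evaluated at $\kappa=\kappa(Y)$, with $x\in I_j$. We require that $|\mathcal E_0-2|,|b-1|\le1/2$ and that all derivatives of $\mathcal E_0$ and $b$ are bounded uniformly in $N$.

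We have $D\operatorname{tr}Y^n=2nN^{-1}Y^{n-1}$. Hence, on $\Omega$, every smooth $f$ satisfies
$$|\partial^\alpha f(\kappa)|\le C/N\quad(|\alpha|\ge1),\qquad\sum_{a,b}|\partial_{ab}f(\kappa)|\le C\sqrt N.\tag{2.5}$$

## 3. Gaussian smoothing

Define
$$\phi_s(Y,E)=\mathbb P_W\big(\lambda_1(Y+\sqrt sW)\le\sqrt{1+s}\,E\big).$$
For $N^{-2}\le s\le s_1:=N^{-1+4\epsilon}$, put
$$\sigma=\sqrt{s/N},\qquad d=N^\epsilon\max(s,N^{-1}),\qquad\Lambda_s=N^{8\epsilon}(Ns)^{-1/2}.$$
Since $\phi_s$ is a Gaussian convolution of a bounded function, its derivatives of order $m$ are $O(N^{2m})$ everywhere.

**Lemma 5.** Let $Y\in\Omega$ and $1\le E\le3$. Let $n$ be the number of eigenvalues of $Y$ in $[\lambda_1-d,\lambda_1]$.

(a) If $|E-\lambda_1|\ge N^{3\epsilon}\sigma$, then $\phi_s=\mathbf 1(\lambda_1\le E)+O(N^{-\infty})$, and all derivatives of $\phi_s$ are $O(N^{-\infty})$.

(b) In all cases, $|\partial^\alpha\partial_E^k\phi_s|\le C\Lambda_s^{|\alpha|}(\sqrt n/\sigma)^k\le CN^k\Lambda_s^{|\alpha|+k}$.

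*Proof.* Write $E'=\sqrt{1+s}\,E=E+O(s)$. Let $P$ be the spectral projection of $Y$ onto $[\lambda_1-d,\lambda_1]$, and let $Q=I-P$. Suppose for now that $E'\ge\lambda_1-d/2$. Let $R_0$ be the inverse of $E'-Y$ on the range of $Q$, extended by zero. The definition of $\Omega$ and a dyadic decomposition give
$$P_{aa}\le6d,\qquad n\le6Nd,\qquad\|R_0\|\le2/d,\qquad(R_0)_{aa}\le C\log N.$$

For deterministic $A,B$, Chevet's inequality and Gaussian concentration give, w.o.p.,
$$\|AWB\|\le CN^{-1/2}\log N\,\big(\|A\|_{HS}\|B\|+\|A\|\|B\|_{HS}\big).$$
Thus $\sqrt s\|PWP\|\le C\sigma\sqrt n\log N$ w.o.p. Likewise, the event
$$\mathcal G=\big\{\sqrt s\,\|R_0^{1/2}WR_0^{1/2}\|\le\tfrac12,\quad\|R_0^{1/2}WP\|\le\log^2N\big\}$$
holds w.o.p.

Put $X=Y+\sqrt sW-E'$. On $\mathcal G$, the matrix $-QXQ$ is positive on the range of $Q$, and its inverse $R$ satisfies $R\le2R_0$. By the Schur complement criterion,
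$$X\le0\iff S+\sqrt s\,PWP\le0,\qquad S:=P(Y-E')P+PXRXP.\tag{3.1}$$
The pair $(S,\mathcal G)$ is independent of $PWP$.

Apply (3.1) with $E'=\lambda_1+(\sigma\sqrt n+s)\log^5N$ for an upper bound, and test on $u_1$ for a lower bound. This gives, w.o.p.,
$$-\sigma\log N\le\lambda_1(Y+\sqrt sW)-\lambda_1(Y)\le(\sigma\sqrt n+s)\log^5N.$$
Here $\sigma\sqrt n+s\le CN^{5\epsilon/2}\sigma$. So under the hypothesis of (a), $\phi_s$ is within $O(N^{-\infty})$ of the constant $\mathbf 1(\lambda_1\le E)$ on a cube of side $N^{-10}$ in any fixed set of variables. Then (2.3) proves (a). Since $d\ge N^\epsilon\sigma$, the same argument proves (b) when $E'<\lambda_1-d/2$.

For the remaining case of (b), keep $P,Q,\mathcal G$ fixed and let $(Y,E)$ vary in such a cube. By (3.1),
$$\phi_s=\mathbb E[\mathbf 1_{\mathcal G}\,\varphi(S/\sigma)]+O(N^{-\infty}),\qquad\varphi(A):=\mathbb P(A+\sqrt NPWP\le0).$$
The derivatives of order $m$ of both $\phi_s$ and the expectation are $O(N^{4m})$ on the cube. By (2.3), the derivatives of the error are also $O(N^{-\infty})$. Gaussian integration by parts bounds the derivative of $\varphi$ in directions $A_1,\dots,A_m$ by $C_m\prod\|A_i\|_{HS}$, independently of $n$.

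Let $J=P+RXP$. Differentiating $Y-E'$ in a symmetric direction $B$ gives
$$\partial_BS=J^TBJ,\qquad\partial_BJ=RBJ,\qquad\partial_BR=RBR.$$
Hence every derivative of $S$ is a sum of products $J^TB_1RB_2\cdots RB_mJ$.

At the centre of the cube, on $\mathcal G$, both $V=d^{-1/2}J$ and $V=R^{1/2}$ satisfy
$$\|V\|\le Cd^{-1/2},\qquad\|V^Te_a\|\le C\sqrt{\log N}.$$
Each product above is $d$ times a product of factors $V^TB_iV'$. Such a factor has norm $O(\log N)$ for an entry derivative and $O(1/d)$ for an $E$-derivative. Therefore
$$\|\partial^\alpha\partial_E^k(S/\sigma)\|_{HS}\le C\frac{\sqrt n\,d}\sigma(\log N)^{|\alpha|}d^{-k}\qquad(|\alpha|+k\ge1).$$
Since $1\le\sqrt n\,d/\sigma\le\Lambda_s/\log N$, the chain rule proves (b). ∎

For $Y$ satisfying Assumption 1 and a threshold $\mathcal E_x$, define
$$G(x)=\mathbb P(\lambda_1(Y)\le\mathcal E_x),\qquad F(x)=\mathbb E\,\phi_{s_1}(Y,\mathcal E_x).$$
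For $x\in I_j$ and $0<h\le N^{-3/4}$, the Lipschitz bound on $\Theta$ gives
$$\mathbb P(|\lambda_1-\mathcal E_x|\le h)\le CN^{2/3}h+2\|G-\Theta\|_{j+1}.\tag{3.2}$$

**Lemma 6 (removing the smoothing).**
$$\|G-\Theta\|_j\le\|F-\Theta\|_{j+1}+O_*(N^{-1/3}q^{-1})+CN^{-\epsilon}\|G-\Theta\|_{j+2}.$$

*Proof.* Put $F^{(s)}(x)=\mathbb E\phi_s(Y,\mathcal E_x)$ and $s_0=N^{-1+50\epsilon}q^{-2}$. By Lemma 5(a), with $h=2N^{-1+28\epsilon}/q$,
$$F^{(s_0)}(x-h)-O(N^{-\infty})\le G(x)\le F^{(s_0)}(x+h)+O(N^{-\infty}).$$
Thus $\|G-\Theta\|_j\le\|F^{(s_0)}-\Theta\|_{j+1}+O_*(N^{-1/3}/q)$.

It remains to pass from $s_0$ to $s_1$. At fixed $E$, the function $\phi_s$ solves the Ornstein–Uhlenbeck equation
$$2(1+s)\partial_s\phi_s=\sum_{a\le b}\Big(\frac{1+\delta_{ab}}N\partial_{ab}^2-Y_{ab}\partial_{ab}\Big)\phi_s.$$
Evaluate this at $E=\mathcal E_x$, take expectations, and apply (2.1). For $s_0\le s\le s_1$ we have $1\le\Lambda_s\le qN^{-17\epsilon}$, so the remainder is $O(N^{-2})$ for large fixed $\ell$.

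Let $\rho_s=\mathbb P(|\lambda_1-\mathcal E_x|\le N^{3\epsilon}\sigma)$. Lemma 5 and (2.5) bound the other terms as follows.

- The off-diagonal second-order terms cancel, except when the derivative hits $\mathcal E_x$. Those terms contribute $O(\sqrt N\Lambda_s^2\rho_s)$.
- The diagonal second-order terms contribute $O(\Lambda_s^2\rho_s)$.
- The terms of order $l\ge3$ contribute $O(Nq^{2-l}\Lambda_s^l\rho_s)$.

Hence $|\partial_sF^{(s)}|\le CNq^{-1}\Lambda_s^3\rho_s+O(N^{-2})$. Use (3.2) and substitute $\tau=Ns$ to get
$$\|F^{(s_1)}-F^{(s_0)}\|_{j+1}\le\frac{CN^{24\epsilon}}q\int_{N^{50\epsilon}q^{-2}}^{N^{4\epsilon}}\big(N^{-1/3+3\epsilon}\sqrt\tau+\|G-\Theta\|_{j+2}\big)\frac{d\tau}{\tau^{3/2}}.$$
Evaluating the integral proves the lemma. ∎

## 4. Cancellation to all orders

In this section $Y$ satisfies Assumption 1, and $c_l$ refers to $Y$. Fix a threshold $\mathcal E=\mathcal E_x$, and write $s=s_1$ and $\phi=\phi_{s_1}$. Put
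$$\mathcal B=\{|\lambda_1-\mathcal E|\le N^{-1+5\epsilon}\},\qquad\rho=\mathbb P(Y\in\mathcal B)+N^{-1}.$$

Call a smooth function of $Y$ *tame* if it and each of its derivatives are polynomially bounded in $N$ and $\|Y\|$, and are $O_*(\mathbf 1_{\mathcal B}+N^{-1})$ on $\Omega$. A tame function has expectation $O_*(\rho)$. A matrix-valued function is tame if its entries are uniformly tame. When applying (2.1) to tame functions we fix $\ell\ge1+4/\delta$, which makes the remainders negligible.

Our main objects are
$$\Phi=\phi(Y,\mathcal E),\qquad M=(D\phi)(Y,\mathcal E),\qquad\Psi=\tfrac2N(\partial_E\phi)(Y,\mathcal E).$$
By Lemma 5 and (2.5), $M$ and $\Psi$ are tame, and so is
$$D\Phi=M+\tfrac N2(D\mathcal E)\Psi.\tag{4.1}$$

Call a matrix-valued function $A$ *equivariant* if $A(OYO^T)=OA(Y)O^T$ for all orthogonal $O$. Conjugating by diagonal sign matrices shows that $A(Y)$ is diagonal when $Y$ is. Thus $A$ is symmetric and commutes with $Y$. Define
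$$(\mathcal DA)_{ab}=\frac1N\sum_cD_{ac}A_{cb},\qquad y_k(A)=\operatorname{tr}\mathcal D^kA,\qquad p_k=N^{-k}\sum_{i_1,\dots,i_k}D_{i_1i_2}D_{i_2i_3}\cdots D_{i_ki_1},$$
with $y_{-1}=0$. These operations preserve tameness and respect the orthogonal symmetry. The $p_k$ commute with each other and with $\mathcal D$, and $y_{k-1}(D\Phi)=p_k\Phi$.

A *polynomial in $p$* always has bounded degree and bounded deterministic coefficients.

### 4.1 Orthogonal invariance

Let $\Gamma=(V,\mathsf E)$ be a multigraph, with loops allowed and with one marked edge $e_*$. For tame equivariant $A$, put
$$\langle\Gamma,A\rangle=N^{-|V|}\sum_{i:V\to\{1,\dots,N\}}\mathbb E\Big[\Big(\prod_{e\ne e_*}D_{i(e)}\Big)A_{i(e_*)}\Big],$$
where $i(e)$ is the pair of labels at the ends of $e$. This quantity is $O_*(\rho)$.

**Lemma 7.** If $\Gamma$ has $e$ edges, there are polynomials $\pi_1,\dots,\pi_K$ in $p$, independent of $A$, such that
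$$q^{-(e-3)_+/3}\langle\Gamma,A\rangle=\sum_{j=1}^K\mathbb E[\pi_j\,y_{j-1}(A)]+O_*(\rho/N).$$
If $\Gamma$ has a vertex of odd degree, one can take all $\pi_j=0$.

*Proof.* Consider the equivariant tensor $U_{i_1\dots i_{2e}}=D_{i_1i_2}\cdots D_{i_{2e-3}i_{2e-2}}A_{i_{2e-1}i_{2e}}$. Differentiate its equivariance along the rotation generated by $e_ae_{a'}^T-e_{a'}e_a^T$. This gives
$$\sum_b(Y_{a'b}D_{ab}-Y_{ab}D_{a'b})U_{\mathbf i}=\sum_k\big(\delta_{i_ka}U_{\mathbf i[k\to a']}-\delta_{i_ka'}U_{\mathbf i[k\to a]}\big),\tag{4.2}$$
where $\mathbf i[k\to a]$ is $\mathbf i$ with its $k$th index replaced by $a$.

Choose a half-edge $h$ at a vertex $v$ of $\Gamma$, and move it to a new vertex $v'$. Apply (4.2) to the resulting graph, with $a,a'$ the labels of $v,v'$. Take expectations and average over all labellings.

Labellings with a coincidence form a fraction $O(1/N)$ of the total. So the right side of (4.2) gives
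$$\sum_{h'}\langle\Gamma_{h'},A\rangle-\langle\Gamma,A\rangle+O_*(\rho/N).$$
Here $h'$ runs over the other half-edges at $v$, and $\Gamma_{h'}$ has both $h$ and $h'$ moved to $v'$.

By (2.1), the expectation of the left side of (4.2) is
$$\sum_{l=2}^\ell\frac{c_l}{(l-1)!}\,\frac1N\sum_b\mathbb E\big[(D_{a'b}^{l-1}D_{ab}-D_{ab}^{l-1}D_{a'b})U_{\mathbf i}\big]+O_*(\rho/N).$$
The error includes the discrepancy at $b\in\{a,a'\}$. The term $l=2$ vanishes. Therefore
$$\langle\Gamma,A\rangle=\sum_{h'}\langle\Gamma_{h'},A\rangle+\sum_{l=3}^\ell\frac{c_l}{(l-1)!}\big(\langle\Gamma_l^+,A\rangle-\langle\Gamma_l^-,A\rangle\big)+O_*(\rho/N),\tag{4.3}$$
where the graphs $\Gamma_l^\pm$ have $l$ more edges than $\Gamma$.

Delete isolated vertices, and apply (4.3) repeatedly at vertices of degree different from $2$. For $l\ge3$ we have $c_l=O(q^{-l/3})$. After multiplication by $q^{-(e-3)_+/3}$, a graph with $e'$ edges therefore has coefficient $O(q^{-(e'-3)/3})$. We discard it if $e'>K$, because $q^{-(K-2)/3}\le1/N$.

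Every step either increases the number of edges, or keeps it fixed and increases the number of non-isolated vertices. So the procedure ends after boundedly many steps, with disjoint unions of cycles. An unmarked $k$-cycle gives $p_k$. The marked $j$-cycle gives $y_{j-1}(A)$, with $j\le K$.

Finally, a step changes the degree of only one existing vertex. A graph with an odd vertex has at least two, so all of its descendants have an odd vertex. None of them is a union of cycles. ∎

Let $\Pi_l$ consist of two vertices joined by $l$ edges. By (2.1),
$$\mathbb E\operatorname{tr}(YA)=\sum_{l=2}^\ell\frac{c_l}{(l-1)!}\langle\Pi_l,A\rangle+O_*(\rho/N).$$
Lemma 7 now gives polynomials $r_1,\dots,r_K$ in $p$ such that, for every tame equivariant $A$,
$$\mathbb E\operatorname{tr}(YA)=\sum_{j=1}^K\mathbb E[r_j\,y_{j-1}(A)]+O_*(\rho/N).\tag{4.4}$$

### 4.2 The operators $r_j$ act as the free cumulants

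A *coefficient* is a smooth function $f(\kappa(Y))$ whose derivatives in $\kappa$, including order zero, are polynomially bounded uniformly in $N$. For tame invariant functions, write $\psi\equiv\psi'$ if
$$\mathbb E[f\,\pi(\psi-\psi')]=O_*(\rho/N)$$
for every coefficient $f$ and every polynomial $\pi$ in $p$. We use only finitely many instances of such relations, and their choice does not depend on $\epsilon$.

If $\psi$ is tame and invariant, then $\psi/N\equiv0$. By (2.5), $[\pi,f]\psi$ is $1/N$ times a tame function. Thus coefficients and polynomials in $p$ preserve $\equiv$ and commute modulo $\equiv$. Also, $f\psi\equiv0$ if $f=O(1/N)$ w.o.p.

For commuting variables $r=(r_1,\dots,r_K)$, define an operator on sequences $(y_k)_{k\ge0}$ by
$$(T_ry)_k=y_{k-1}+\sum_{j=1}^Kr_j\,y_{k+j-1},\qquad y_{-1}=0.$$
Let $\mathbf e=(1,0,0,\dots)$. Then $(T_\kappa^n\mathbf e)_k$ is a weighted sum over nonnegative $n$-step walks from $k$ to $0$. The step generating function is $\zeta$. Append a final step to $-1$ and apply the cycle lemma to obtain
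$$(T_\kappa^n\mathbf e)_k=\frac{k+1}{n+1}[w^{-k-1}]\zeta^{n+1}.$$
Comparison with (1.2) gives
$$(T_\kappa^n\mathbf e)_0=m_n(\kappa),\qquad n\,(T_\kappa^{n-1}\mathbf e)_{k-1}=k\,\frac{\partial m_n}{\partial\kappa_k}.\tag{4.5}$$

**Lemma 8.** (a) If $A$ is equivariant and both $A$ and $YA$ are tame, then $y(YA)\equiv T_\kappa\,y(A)$ componentwise.

(b) For a coefficient $f$, a tame invariant $\psi$ and $1\le k\le K$,
$$y_{k-1}\big(\tfrac N2(Df)\psi\big)\equiv k\,\frac{\partial f}{\partial\kappa_k}\,\psi.$$

*Proof.* For equivariant $A$ and $i\ge1$, the product rule and $YA=AY$ give
$$\mathcal D(YA)=Y\mathcal DA+\tfrac1NA+(\operatorname{tr}A)I,\qquad y_i(\psi I)=\tfrac1Np_i\psi,$$
$$p_i\operatorname{tr}(YA)=\operatorname{tr}(Yp_iA)+\tfrac{2i}Ny_{i-1}(A).$$
Consequently, up to $1/N$ times a tame function,
$$f\pi\,y_k(YA)=\operatorname{tr}(Y\,f\pi\mathcal D^kA)+f\pi\,y_{k-1}(A).$$
Applying (4.4) to $f\pi\mathcal D^kA$ yields $y(YA)\equiv T_r\,y(A)$, with the polynomials $r_j$ of (4.4).

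All the matrices $Y^n\psi$ are tame, and $y(\psi I)\equiv\psi\,\mathbf e$. By induction,
$$y(Y^n\psi)\equiv(T_r^n\mathbf e)\psi.\tag{4.6}$$
The zeroth component says that $m_n(\kappa)\psi\equiv m_n(r)\psi$ for $n\le K$ and every tame invariant $\psi$. The operators involved commute modulo $\equiv$, so the same holds for every polynomial in $m_1,\dots,m_K$. Inverting (1.2) gives $\kappa_j\psi\equiv r_j\psi$. This proves (a).

For (b), write
$$\tfrac N2Df=\sum_{n\le K}\frac{\partial f}{\partial m_n}\,nY^{n-1}.$$
Then use (4.6) with $r$ replaced by $\kappa$, the second identity in (4.5), and the chain rule. ∎

### 4.3 Congruence invariance

Let $E'=\sqrt{1+s}\,E$. The set $\{X\le E'\}$ is invariant under $X-E'\mapsto B(X-E')B^T$ for invertible $B$. Differentiating at $B=I$ gives, in the sense of distributions,
$$\sum_c(X-E')_{ac}D_{cb}\mathbf 1(X\le E')=0.$$
Convolution with the law of $\sqrt sW$ replaces $X_{ac}$ by $Y_{ac}+\frac sND_{ac}$. Together with translation invariance, this gives two exact identities:
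$$(Y-E')D\phi+s\,\mathcal DD\phi=0,\qquad\sqrt{1+s}\,\operatorname{tr}D\phi=-\tfrac2N\partial_E\phi.\tag{4.7}$$
Since $s=O_*(1/N)$, it follows that $N(Y-\mathcal E)M$ is tame and that $y_0(M)\equiv-\Psi$.

**Proposition 9.** Let $\xi=(\mathcal E-L)/\beta$, regarded as a function of $\kappa$. If $|\xi|\le N^{-1/2}$ w.o.p., then
$$p_k\Phi\equiv k\beta\,\frac{\partial\xi}{\partial\kappa_k}\,\Psi\qquad(1\le k\le K).$$

*Proof.* By Lemma 8(a) and (4.7), $T_\kappa\,y(M)\equiv\mathcal E\,y(M)$. We first construct an approximate solution of this recursion. For $\kappa$ near $\kappa^0$, define
$$\mathcal V(g)=\Big[g'+\frac{\xi\beta}{3\zeta''}\Big(g'''-\frac{\zeta'''}{\zeta''}g''\Big)\Big]_{w=w_*},\qquad v_k=\mathcal V(w^{k+1}).$$
Extend the $v_k$ to coefficients, with $v_{-1}=0$ and $v_0=1$. Implicit differentiation of $\zeta'(w_*)=0$ gives
$$v_{k-1}=k\Big(\frac{\partial L}{\partial\kappa_k}+\xi\frac{\partial\beta}{\partial\kappa_k}\Big)\qquad(1\le k\le K).\tag{4.8}$$

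Moreover, $(T_\kappa v)_k-\mathcal Ev_k=\mathcal V(g)$, where $g=(\zeta-L-\beta\xi)u$ and $u=w^{k+1}$. At $w_*$,
$$g'=-\beta\xi u',\qquad g''=\zeta''u+O(\xi),\qquad g'''=\zeta'''u+3\zeta''u'+O(\xi).$$
The terms linear in $\xi$ cancel in $\mathcal V(g)$. Hence $\mathcal V(g)=O(\xi^2)=O(1/N)$ w.o.p.

It follows that $z_k=y_k(M)+v_k\Psi$ satisfies $z_{-1}=0$, $z_0\equiv0$ and
$$z_{k+1}\equiv\mathcal Ez_k-z_{k-1}-\sum_{j=1}^K(\kappa_j-\kappa_j^0)z_{k+j-1}\qquad(k\ge0).$$
Let $\mathfrak I$ be the ideal of coefficients generated by the $\kappa_j-\kappa_j^0$. By induction on $k$, each $z_k$ is equivalent to a finite combination of the $z_i$ with coefficients in $\mathfrak I$. Substituting this statement into itself puts the coefficients in $\mathfrak I^m$, for any fixed $m$. For $m\ge4/\delta$ they are $O(1/N)$ on $\Omega$. Thus $z_k\equiv0$ for every $k$.

By (4.1) and Lemma 8(b),
$$p_k\Phi=y_{k-1}(D\Phi)\equiv\Big(-v_{k-1}+k\frac{\partial\mathcal E}{\partial\kappa_k}\Big)\Psi.$$
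Now use (4.8) and $\mathcal E=L+\beta\xi$. ∎

## 5. The statistic for the GOE

We first record a stability lemma, which is also used for Theorem 2.

**Lemma 10.** For $t\in[0,1]$, let $Y_t$ satisfy Assumption 1 with $q=\sqrt N$, and let $\mathcal E_{t,x}$ be thresholds, uniformly in $t$. Put $F_t(x)=\mathbb E\phi_{s_1}(Y_t,\mathcal E_{t,x})$. Suppose that on every $I_j$,
$$|F_0-\Theta|\le CN^{-2/3},\qquad|\partial_tF_t|\le CN^{-2}|\partial_x^2F_t|+CN^{-2/3}.$$
Then $\|F_1-\Theta\|_j\le CN^{-2/3}$.

*Proof.* By (2.2), the number $n$ in Lemma 5 is at most $N^\epsilon$ w.o.p. Since $\sigma=N^{-1+2\epsilon}$, Lemma 5(b) gives $|\partial_x^mF_t|\le C_mN^{(1-3\epsilon/2)m}$.

Apply (2.3) to $F_t-\Theta$, with $h=N^{-1+\epsilon}$ and $m$ large. Since $|\Theta''|\le CN^{4/3}$, we get
$$N^{-2}\|\partial_x^2F_t\|_j\le CN^{-2/3}+CN^{-2\epsilon}\|F_t-\Theta\|_{j+1}.$$
Integrate the bound on $\partial_tF_t$, and apply (2.4) to $\Delta_j=\sup_t\|F_t-\Theta\|_j$. ∎

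Put $k_0=(K-1)/2$ and define the threshold
$$\mathcal E_x^*=L+\beta\,(x-k_0/N).$$
Then $\lambda_1\le\mathcal E_x^*$ if and only if $\widehat\lambda\le N^{2/3}(x+\frac1{2N})$.

**Lemma 11.** $\|\mathbb E\phi_{s_1}(W,\mathcal E^*_\cdot)-\Theta\|_j\le CN^{-2/3}$.

*Proof.* We apply Lemma 10 with $Y_t=W$ and $\mathcal E_{t,x}=(1-t)(2+x)+t\mathcal E_x^*$. Gaussian stability gives $F_0(x)=\mathbb P(\lambda_1(W)\le2+x)$, so Lemma 4 supplies the initial condition.

By (2.2), $\mathcal E_{t,x}=2+x+O_\prec(1/N)$. Lemma 4 therefore gives $\rho=O_*(N^{-1/3})$. In this proof, $\approx$ denotes equality up to $O_*(\rho N^{-1/2})=O_*(N^{-5/6})$.

Write $m_n^0=m_n(\kappa^0)$ and $Z_n=N(\operatorname{tr}W^n-m_n^0)$, so that $Z_n\prec1$. Since $\partial L/\partial\kappa_j=1$ at $\kappa^0$, Taylor expansion gives
$$2\,\partial_tF_t\approx\mathbb E\Big[\Big(\sum_{j,n\le K}\frac{\partial\kappa_j}{\partial m_n}(m^0)\,Z_n-k_0\Big)\Psi\Big].\tag{5.1}$$
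Gaussian integration by parts gives
$$\mathbb E[\operatorname{Tr}W^{n+1}\Psi]=\mathbb E\Big[\Big(N\sum_{i+j=n-1}\operatorname{tr}W^i\operatorname{tr}W^j+n\operatorname{tr}W^{n-1}\Big)\Psi\Big]+\mathbb E\operatorname{tr}(W^nD\Psi).\tag{5.2}$$

To evaluate the last term, write $D\Psi=M'+\frac N2(D\mathcal E)\Psi'$. Here $M'=\frac2ND\partial_E\phi$ and $\Psi'=\frac4{N^2}\partial_E^2\phi$, both evaluated at $(W,\mathcal E)$. Differentiating (4.7) in $E$ shows that $N(W-\mathcal E)M'$ is tame and that $\sqrt{1+s}\operatorname{tr}M'=-\Psi'$. The inequality $|\operatorname{tr}(BA)|\le\sqrt N\|B\|\max|A_{ab}|$ then gives
$$\mathbb E\operatorname{tr}(W^nD\Psi)\approx\mathbb E\big[\big(-\mathcal E^n+\tfrac N2\operatorname{tr}(W^nD\mathcal E)\big)\Psi'\big].$$
The factor multiplying $\Psi'$ is a smooth function of finitely many normalized traces. By (2.2), it is a bounded deterministic number plus $O_\prec(1/N)$.

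Linearizing (5.2) and inducting on $n$, we obtain
$$\mathbb E[Z_n\Psi]\approx\mu_n\mathbb E\Psi+b_n\mathbb E\Psi',$$
where the $b_n$ are bounded and deterministic, and
$$\mu_0=0,\qquad\mu_{n+1}=2\sum_{i+j=n-1}m_i^0\mu_j+n\,m_{n-1}^0.$$

Let $g(z)=\sum m_n^0z^{-n-1}$, so that $z=g+1/g$. The recursion gives
$$\sum_n\mu_nz^{-n-1}=\frac{-g'}{z-2g}=-g'\,(g+g^3+g^5+\cdots).$$
On the other hand, $\zeta(g(z))=z$ gives $\partial g/\partial\kappa_j=-g'g^{j-1}$. Hence $\sum_n(\partial\kappa_j/\partial m_n)\mu_n$ equals $1$ for even $j$ and $0$ for odd $j$.

There are exactly $k_0$ even indices $j\le K$, so the multiples of $\mathbb E\Psi$ cancel in (5.1). What remains is a bounded multiple of $\mathbb E\Psi'\approx4N^{-2}\partial_x^2F_t$. For small $\epsilon$, Lemma 10 applies. ∎

## 6. Proofs of the main results

Let $Y_t=\sqrt t\,H+\sqrt{1-t}\,W$. These matrices satisfy Assumption 1 uniformly in $t\in[0,1]$. Fix a threshold, and let $\Pi_\circ$ be one vertex with two loops.

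Differentiate $\mathbb E\Phi(Y_t)$, expand in $h_{ab}$ as in (2.1), and integrate by parts in $W_{ab}$. The off-diagonal second-order terms cancel, leaving
$$\frac d{dt}\mathbb E\Phi(Y_t)=\frac N4\sum_{l=3}^\ell\frac{t^{l/2-1}c_l}{(l-1)!}\langle\Pi_l,D\Phi\rangle+\frac{\gamma_2-2}8\langle\Pi_\circ,D\Phi\rangle+O_*(\rho/q).\tag{6.1}$$
Here $c_l$ and $\gamma_2=N\mathbb Eh_{11}^2$ refer to $H$, while $\rho$ and the brackets refer to $Y_t$. The error contains the diagonal terms of order $l\ge3$.

**Proof of Theorem 1.** Use the threshold $\mathcal E_x^*$, and let $F_t,G_t$ be the functions $F,G$ of Section 3 for $Y_t$.

For this threshold, $\xi=x-k_0/N$ does not depend on $\kappa$. Proposition 9 therefore gives $p_k\Phi\equiv0$ for all $k\le K$. Apply Lemma 7 to each graph in (6.1), using $Nc_l=O(Nq^{-1}q^{-(l-3)/3})$. This gives
$$|\partial_tF_t(x)|=O_*(\rho/q).$$

Let $\Delta_j=\sup_t\|G_t-\Theta\|_j$. For $x\in I_{j+1}$, (3.2) gives $\rho=O_*(N^{-1/3}+\Delta_{j+2})$. Integrating in $t$ and using Lemma 11, we get
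$$\sup_t\|F_t-\Theta\|_{j+1}\le CN^{-2/3}+CN^{C\epsilon}q^{-1}\big(N^{-1/3}+\Delta_{j+2}\big).$$
Choose $\epsilon$ so small that $C\epsilon\le\omega$ and $N^{C\epsilon}/q\le N^{-\epsilon}$. Lemma 6 then yields
$$\Delta_j\le C\big(N^{-2/3}+N^{-1/3+\omega}q^{-1}+N^{-\epsilon}\Delta_{j+2}\big).$$
Now (2.4) proves the theorem. ∎

**Proof of Theorem 2.** Take $\delta=1/2$ and $K=9$, and use the deterministic thresholds
$$\mathcal E_{t,x}=2+x+a_t/N,\qquad a_t=t^2\gamma_4+t(\gamma_2-2).$$
Theorem 1 applied to $Y_t$, together with (2.2), gives $\rho=O_*(N^{-1/3})$. Again let $\approx$ denote equality up to $O_*(N^{-5/6})$.

In (6.1), the terms $l\ge5$ are negligible because $Nc_l=O(N^{-1/2})$. The term $l=3$ is $O_*(\sqrt N\rho/N)$, by the last assertion of Lemma 7.

For the two remaining graphs, apply (4.3) at each vertex of degree four. The terms of (4.3) containing $c_l$ are $O_*(\rho N^{-1/2})$. Each such vertex has three pairings of its half-edges, and so
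$$\langle\Pi_4,D\Phi\rangle\approx\mathbb E(3p_2^2+6p_4)\Phi,\qquad\langle\Pi_\circ,D\Phi\rangle\approx\mathbb E(p_1^2+2p_2)\Phi.$$

By (2.2), w.o.p. we have $\xi=O(N^{-3/5})$ and $\beta\,\partial\xi/\partial\kappa_k=-1+O(N^{-3/5})$. Proposition 9 thus allows us to replace each $p_k$ by $kp_1$ in these expressions. Including the time derivative of the threshold, we find
$$\partial_tF_t\approx\frac{\dot a_t}2\,\mathbb E\Psi+\Big(t\gamma_4+\frac{\gamma_2-2}2\Big)\mathbb E\,p_1\Phi+\Big(\frac{t\gamma_4}2+\frac{\gamma_2-2}8\Big)\mathbb E\,p_1^2\Phi.$$

By (4.7), $\mathbb Ep_1\Phi\approx-\mathbb E\Psi$ and $\mathbb Ep_1^2\Phi\approx4N^{-2}\partial_x^2F_t$. The first two terms therefore cancel. Lemmas 4 and 10 give $\|F_1-\Theta\|_j\le CN^{-2/3}$. Lemma 6 and (2.4) give the same bound for $G_1$.

Finally, $G_1(x)=\mathbb P(\lambda_1(H)\le2+x+a_1/N)$ and $a_1-\frac12=\gamma_4+\gamma_2-\frac52$. This is the claim. ∎

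**Proof of Corollary 3.** By [HY, Theorem 1.6 and Proposition 2.4], there is a random probability measure $\widetilde\rho$ with support $[-\widetilde L,\widetilde L]$ and the following properties.

- Its Stieltjes transform solves $1+zm+m^2+\sum_{l=1}^{l_0}a_{2l}m^{2l}=0$, where $l_0$ is fixed and $a_{2l}\prec1/q$.
- The $k$th eigenvalue of $H$ is within $O_\prec(N^{-2/3}\min(k,N+1-k)^{-1/3})$ of the corresponding quantile of $\widetilde\rho$.

Take $K\ge2l_0$. With $w=-m$, the equation reads $z=\zeta(w)$ for the vector $\widetilde\kappa=\kappa^0+(0,a_2,0,a_4,\dots)$. Hence $\widetilde\rho$ has moments $m_n(\widetilde\kappa)$. Its right edge is the value of $\zeta$ at the first positive critical point, so $\widetilde L=L(\widetilde\kappa)$.

Summing the rigidity estimates gives $\operatorname{tr}H^n-m_n(\widetilde\kappa)\prec1/N$. Thus $L(\kappa(H))-\widetilde L\prec1/N$. The statistic in the corollary is therefore $\widehat\lambda+O_\prec(N^{-1/3})$, and Theorem 1 gives the claim.

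For the last assertion, use the averaged local law [EKYY1, Theorem 2.8]. Away from $\pm2$, it bounds the error in the Stieltjes transform by $O_\prec(q^{-2}+(N\operatorname{Im}z)^{-1})$. Contour integration gives $\beta-1\prec q^{-2}$. Since $\lambda_1-\widetilde L\prec N^{-2/3}$, omitting $\beta$ changes the statistic by $O_\prec(q^{-2})$. This is $O_\prec(N^{-1/3})$ when $q\ge N^{1/6}$. ∎

## Appendix. Lemma 4 for odd $N$

By [DE], $W$ has the same eigenvalue distribution as a tridiagonal matrix $J_N$ with independent entries. Its diagonal entries are $g_k/\sqrt N$, with $g_k\sim\mathcal N(0,2)$. Its off-diagonal entries are $\sqrt{1-k/N}\,X_{N-k}$, with $X_n\sim\chi_n/\sqrt n$. Let $m=\lfloor N^{3/5}\rfloor$.

*Reduction to a corner.* W.o.p. all $|g_k|$ and $|\chi_n-\sqrt n|$ are at most $\log N$. The block $J'$ on the indices larger than $m/2$ then has norm at most $2-cN^{-2/5}$. By rigidity, $\lambda_1\ge2-N^{-1/2}$ w.o.p.

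On that block, the top eigenvector is a bounded multiple of $(\lambda_1-J')^{-1}$ applied to the first basis vector of the block. The Neumann series shows that its part on the indices at least $m$ has norm $O(e^{-cN^{1/5}})$. So w.o.p. $\lambda_1(J_N)$ is within $N^{-2}$ of the top eigenvalue of the upper left $m\times m$ corner. The same holds for $J_{N+1}$.

*Coupling the corners.* The density of $X_{n+1}$ with respect to the law of $X_n$ is proportional to
$$xe^{(1-x^2)/2}=1+O((x-1)^2).$$
The chi-square divergence, and hence the relative entropy, is therefore $O(n^{-2})$. By Pinsker's inequality, we can arrange that $X_{N-k}=X_{N+1-k}$ for all $k<m$, outside an event of probability $O(\sqrt m/N)=O(N^{-7/10})$.

Use the same $g_k$ in both matrices. Outside an event of probability $O(N^{-7/10})$, the two corners then differ in norm by $O(m/N^2+N^{-3/2}\log N)=O(N^{-7/5})$.

Both $N^{-7/10}$ and $N^{2/3}N^{-7/5}$ are $o(N^{-2/3})$. Replacing $N$ by $N+1$ changes $\Theta$ by $O(1/N)$. So the result for the even size $N+1$ implies the result for $N$. ∎
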